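# On the torsion of twisted products of rational elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A/\mathbb Q$ be an abelian variety of dimension $g$ that is isogenous over $\overline{\mathbb Q}$ to a product of elliptic curves, each with rational $j$-invariant or with complex multiplication. We prove that $A(\mathbb Q)_{\rm tors}$ has order at most $16^g$ and that its odd part has order at most $9^g$. Both bounds are attained for every $g$. If $A$ is simple over $\mathbb Q$ and $g\ge2$, then $16$ can be replaced by $12$.

---

Let $A$ be an abelian variety of dimension $g$ over a number field $K$. The group $A(K)_{\rm tors}$ is finite, and the torsion conjecture predicts that its order is bounded in terms of $g$ and $[K:\mathbb Q]$ (see [3]). Throughout, $\mathcal C_n$ is a cyclic group of order $n$, and "geometrically" means "over $\overline{\mathbb Q}$".

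For $g=1$ the conjecture is a theorem of Merel [19], and the optimal bounds are known in small degree, most recently in degrees $5$ and $6$ [20, 21]. The first result of this kind is Mazur's [16]: an elliptic curve over $\mathbb Q$ has at most $16$ rational torsion points. In higher dimension, taking products shows that no bound below $16^g$ is possible. We ask whether twists and isogenies of products can do better. We use the following notation.

* Let $\mathcal A(g)$ be the set of abelian varieties over $\mathbb Q$ of dimension $g$ that are geometrically isogenous to a product of elliptic curves, each of which has rational $j$-invariant or complex multiplication (CM).
* Let $B(g)$ be the supremum of $\#A(\mathbb Q)_{\rm tors}$ for $A\in\mathcal A(g)$.
* Let $B^{\rm odd}(g)$ be the supremum of the odd part of $\#A(\mathbb Q)_{\rm tors}$ for $A\in\mathcal A(g)$.

The sets $\mathcal A(g)$ contain the twists of powers of $E/\mathbb Q$ constructed by Mazur, Rubin and Silverberg [18]. They also contain every isogeny factor of a Weil restriction $\operatorname{Res}_{K/\mathbb Q}E_K$, for every number field $K$. Every prime is the order of a rational point on some such variety (Example 3.2).

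We recall what is known. Silverberg [25] bounded the torsion of CM abelian varieties. Clark and Xarles [5] gave local bounds when the special fibre of the Néron model contains no split torus, a condition that may fail at any given prime for a member of $\mathcal A(g)$. Laga, Schembri, Shnidman and Voight [13] obtained the bound $18$ for surfaces over $\mathbb Q$ whose geometric endomorphism ring is a maximal order in a quaternion division algebra. Split Jacobians with large torsion were constructed by Howe, Leprévost and Poonen [9]; see [1] for recent work and open questions in genus two.

The number $B(g)$ is known to be finite. Indeed, $A$ becomes isogenous to a product over a field whose degree is bounded in terms of $g$ [26], and Merel's theorem applies there. However, that degree can exceed $g!$. Even with the polynomial bounds for rational $j$-invariants of Clark and Pollack [4] and Bourdon [2], this route only leads to bounds of the shape $\exp(cg^2\log g)$. To our knowledge, no bound of the form $C^g$ has appeared in the literature.

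Our first result gives the exact values in every dimension.

**Theorem 1.** *For every $g\geq 1$ we have*
$$B(g)=16^g\qquad\text{and}\qquad B^{\rm odd}(g)=9^g.$$
*If $A\in\mathcal A(g)$ has exactly $16^g$ rational torsion points, then $A$ is isogenous over $\mathbb Q$ to a product of elliptic curves with torsion subgroup $\mathcal C_2\times\mathcal C_8$.*

Our second result treats the varieties that do not decompose over $\mathbb Q$.

**Theorem 2.** *If $g\ge2$ and $A\in\mathcal A(g)$ is simple over $\mathbb Q$, then $\#A(\mathbb Q)_{\rm tors}\le12^g$.*

For powers of a single curve in odd dimension, no hypothesis on the curve is needed.

**Corollary 3.** *Let $g$ be odd, and let $A/\mathbb Q$ be geometrically isogenous to $E^g$ for some elliptic curve $E/\overline{\mathbb Q}$. Then $\#A(\mathbb Q)_{\rm tors}\le16^g$, and this bound is attained.*

**Remark.** We do not claim that $12$ is optimal in Theorem 2. Our results do not cover all geometrically split varieties. They leave out those with a non-CM factor that is not isogenous to a curve over $\mathbb Q$, such as Weil restrictions of general elliptic curves. The proofs do not assume Serre's uniformity conjecture. They use the classification of finite simple groups, through Theorem 5.

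## 1. Auxiliary results

For an elliptic curve $E/\mathbb Q$, we write $T_pE$ and $V_pE$ for the Tate modules and $\Delta$ for the discriminant. We write $\Phi_m$ for the $m$-th cyclotomic polynomial and $v$ for the valuation on $\overline{\mathbb Q}_p$ with $v(p)=1$. For a finite group $G$, the commutator subgroup is $G'$ and the largest normal $p$-subgroup is $O_p(G)$.

The arithmetic input is the following.

**Theorem 4** (Mazur [16, 17], Kenku [11]; see the tables in [15]). *Let $E/\mathbb Q$ be an elliptic curve.*

1. *The group $E(\mathbb Q)_{\rm tors}$ is isomorphic to $\mathcal C_m$ with $m\le10$ or $m=12$, or to $\mathcal C_2\times\mathcal C_{2m}$ with $m\le4$. All these groups occur.*
2. *Suppose that $E$ has no CM and has a cyclic $\mathbb Q$-rational isogeny of degree $N$. Then $N\le18$ and $N\ne14$, or $N\in\{21,25,37\}$. If $N\in\{15,21,37\}$, then $j(E)<1728$, and so $\Delta<0$.*

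From group theory we need two generation results.

**Theorem 5.** *Let $S$ be a non-abelian finite simple group.*

1. (Guralnick [7]) *$S$ is generated by an involution and a Sylow $2$-subgroup.*
2. (King [12]) *$S$ is generated by an involution $t$ and an element $x$ of prime order $r$.*

In (2) the prime $r$ is odd, since two involutions generate a dihedral group. Moreover $\langle x,txt\rangle$ is normal in $S$, hence equal to $S$. Thus $S$ is generated by two Sylow $2$-subgroups, and also by two Sylow $r$-subgroups. We will use this to halve the dimension of a fixed space, a standard device in representation theory (see for instance [8]).

We also use two facts from [24, §2]. An irreducible subgroup of $\operatorname{GL}_2(\mathbb F_p)$ of order divisible by $p$ contains $\operatorname{SL}_2(\mathbb F_p)$. An absolutely irreducible subgroup of order prime to $p$ has projective image dihedral, $A_4$, $S_4$ or $A_5$.

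As in Katz [10], we treat a whole isogeny class at once by considering all stable lattices. If $X$ is a continuous finite-dimensional representation of a profinite group $H$ over $\mathbb Q_p$, we put
$$h(H,X)=\sup_T\ \#(X/T)^H,$$
where $T$ runs through the $H$-stable lattices in $X$.

**Lemma 6.** *The following properties hold.*

1. *If $H_1\subseteq H$ is a closed subgroup, then $h(H,X)\le h(H_1,X)$.*
2. *If $Y\subseteq X$ is a subrepresentation, then $h(H,X)\le h(H,Y)\,h(H,X/Y)$.*
3. *If $\sigma\in H$, then $h(H,X)\le p^{\,v(\det(1-\sigma\mid X))}$.*
4. *If $Q$ is a finite normal subgroup of $H$ of order prime to $p$, then $h(H,X)\le h(H,X^Q)$.*
5. *If $h(H,X)>1$, then $T/pT$ has a trivial composition factor for every stable lattice $T$.*

*Proof.* Part (1) is clear, and (2) follows from the left exactness of invariants. The bound in (3) is the order of the kernel of $1-\sigma$ on $X/T$. For (4), averaging over $Q$ gives $(X/T)^Q=X^Q/(T\cap X^Q)$. For (5), an invariant element of order $p$ lies in $p^{-1}T/T$, and the composition factors of $T/pT$ do not depend on $T$ by Brauer–Nesbitt. ∎

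Until Proposition 10, we fix an elliptic curve $E/\mathbb Q$ without CM. Our main argument is an induction, which requires groups slightly more general than Galois groups. For a finite set of primes $\mathcal P$, let $I_{\mathcal P}$ be the image of $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ in $\prod_{p\in\mathcal P}\operatorname{GL}(V_pE)$.

* A *datum* $(\mathcal P,U,H)$ consists of such a set $\mathcal P$, a $\mathbb Q$-vector space $U$ of finite dimension $n$, and a closed subgroup $H\subseteq I_{\mathcal P}\times\operatorname{GL}(U)$. We require that $H$ project onto $I_{\mathcal P}$ and have finite image $G$ in $\operatorname{GL}(U)$.
* For $p\in\mathcal P$, we put $h_p=h(H,V_pE\otimes U)$. The datum is *reduced* if $U$ is irreducible, $n\ge2$, and $h_p>1$ for all $p\in\mathcal P$.
* Let $\Gamma_p\subseteq\operatorname{GL}_2(\mathbb F_p)$ be the image of Galois on the semisimplification of $E[p]$ if $p\ne3$, and on $E[3]$ itself if $p=3$. We call $p$ *reducible* or *irreducible* according to the Galois module $E[p]$.
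* Let $H_p$ be the kernel of $H\to\Gamma_p$, and let $K_p$ be the image of $H_p$ in $G$.

The group $H_p$ acts on $V_pE$ through a pro-$p$ group, and $G/K_p$ is a quotient of $\Gamma_p$. If $K_p=1$, then $H\simeq I_{\mathcal P}$, and $G$ is the Galois group of a subfield of $\mathbb Q(E[p])$.

An odd irreducible prime is absolutely irreducible, because complex conjugation has eigenvalues $1$ and $-1$. In that case $\Gamma_p$ is non-abelian and its centre consists of scalars. If $U$ is irreducible, then $U^N=0$ for every normal subgroup $N\neq1$ of $G$.

Once $p$ is fixed, $\operatorname{tr}\sigma$, $\det\sigma$ and $\det\Phi_m(\sigma)$ refer to the action of $\sigma\in H$ on $V_pE$. The map $\det:H\to\mathbb Z_p^\times$ is surjective. If $\sigma$ has characteristic polynomial $\prod_m\Phi_m^{n_m}$ on $U$, then
$$\det(1-\sigma\mid V_pE\otimes U)=\pm\prod_m\big(\det\Phi_m(\sigma)\big)^{n_m}.\tag{1.1}$$

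**Proposition 7.** *Let $(\mathcal P,U,H)$ be reduced, and let $q\in\mathcal P$.*

1. *Every element of $K_q$ of order prime to $q$ is the image of an element of $H$ that acts trivially on $V_qE$.*
2. *For every prime $p\ne q$, the group $O_p(G)$ embeds in $G/K_q$. Hence, if $O_p(G)\ne1$, then $p\mid q^2-1$. If moreover $q=2$, then $p=3$, the group $O_3(G)$ has order $3$, and $2$ is irreducible.*
3. *If $q$ is irreducible, then the kernel of $H\to G$ lies in $H_q$, so that $G/K_q\simeq\Gamma_q$.*
4. *If $N$ is a non-abelian minimal normal subgroup of $G$, then $1\times N\subseteq H$.*

*Proof.* (1) Lift the element to $H_q$, and take the prime-to-$q$ part of the lift.

(2) Put $N=O_p(G)\cap K_q$. By (1), $1\times N$ is a normal subgroup of the image of $H$ in $\operatorname{GL}(V_qE)\times G$. If $N\ne1$, then $U^N=0$, and Lemma 6(4) gives $h_q=1$, a contradiction. The other claims follow because $G/K_q$ is a quotient of $\Gamma_q\subseteq\operatorname{GL}_2(\mathbb F_q)$, and $\Gamma_2$ is trivial when $2$ is reducible.

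(3) Let $R$ be the kernel. Since $R$ is normal, $E[q]$ is a semisimple $R$-module, and $E[q]^R$ is either $0$ or $E[q]$. Let $\Lambda\subset U$ be a $G$-stable lattice. The reduction of $T_qE\otimes\Lambda$ is isomorphic to $E[q]^n$ as an $R$-module. By Lemma 6(5) it has a trivial composition factor, so $E[q]^R=E[q]$.

(4) The group $\operatorname{GL}_2(\mathbb F_q)$ has no non-abelian simple subgroup. For $q=2$ it is solvable. For odd $q$ such a subgroup would lie in $\operatorname{SL}_2(\mathbb F_q)$, whose only involution is central. Now $G/K_q$ is solvable if $q$ is reducible, and is $\Gamma_q$ otherwise. So $N$ does not embed in $G/K_q$, and by minimality $N\subseteq K_q$.

The group $N$ is generated by elements of order prime to $q$. By (1), the normal subgroup
$$\widetilde N_q=\{\sigma\in H:\ \sigma\text{ is trivial on }V_qE\text{ and has image in }N\}$$
maps onto $N$. This holds for every $q\in\mathcal P$. The iterated commutator of the groups $\widetilde N_q$ lies in their intersection, and it maps onto $N$ because $N$ is perfect. ∎

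The next result controls the groups that have no non-abelian minimal normal subgroup.

**Theorem 8.** *Let $(\mathcal P,U,H)$ be reduced, and suppose that every minimal normal subgroup of $G$ is abelian. All the primes mentioned below are assumed to lie in $\mathcal P$.*

1. *If $K_p\ne1$, then $O_p(G)\ne1$. There is at most one odd prime $p$ with $K_p\ne1$, and it satisfies $h_p\le3^n$.*
2. *There is at most one odd irreducible prime $p$ with $K_p=1$, and it satisfies $h_p\le3^{n/2}$.*
3. *If $p\ge5$ is reducible and $K_p=1$, then $G$ is cyclic of order dividing $p-1$. Moreover, some curve $\mathbb Q$-isogenous to $E$ has a cyclic $\mathbb Q$-rational isogeny of degree $h_p$.*
4. *If $2$ is irreducible, then $h_2\le4^n$. If also $\mathbb Q(\sqrt\Delta)\ne\mathbb Q(i)$, then $h_2\le2^n$.*
5. *If $2$ is reducible, then $h_2\le32^{n/2}$. If also $G\simeq\mathcal C_4$, then $h_2\le8$.*
6. *If $3$ is reducible and $K_3=1$, then $n=2$, $\mathcal P\subseteq\{2,3\}$ and $h_3\le27$. If also $2\in\mathcal P$, then $h_2\le4$.*
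7. *If $2$ is irreducible, $\mathbb Q(\sqrt\Delta)=\mathbb Q(i)$ and $K_3\ne1$, then $\mathcal P=\{2,3\}$.*

*Proof.* (1) The group $K_p$ contains a minimal normal subgroup $N$ of $G$. By Proposition 7(2), $N$ is an elementary abelian $p$-group. If two odd primes $p<q$ had $K_p,K_q\neq1$, the same proposition would give $q\mid p^2-1$, which is impossible.

Let $p$ be odd. Since $U^N=0$, the $N$-module $U$ is a sum of $n/(p-1)$ subspaces. On each of them, some element of $N$ has characteristic polynomial $\Phi_p$. We claim that
$$v(\det\Phi_p(\sigma))=2\qquad\text{for every }\sigma\in H_p.$$
For $p=3$ we have $\sigma=1+3Y$ on $T_3E$, so $\Phi_3(\sigma)=3(1+3Y+3Y^2)$. For $p\ge5$, each eigenvalue $\alpha$ of $\sigma$ has degree at most $2$ over $\mathbb Q_p$ and satisfies $v(\alpha-1)>0$. Hence $v(\alpha-1)\ge1/2>1/(p-1)$, and $v(\Phi_p(\alpha))=1$. This proves the claim.

Applying Lemma 6(1)–(3) to the preimage of $N$ in $H_p$, we obtain $h_p\le p^{2n/(p-1)}\le3^n$.

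(2) Let $p$ be such a prime. By Proposition 7(3), $G\simeq\Gamma_p$ is the Galois group of $\mathbb Q(E[p])$. The projective image of $\Gamma_p$ has abelianization of order at most $4$, so $[G:G']\le4(p-1)$.

Suppose that $q>p$ is a second such prime. Then $\mathbb Q(\zeta_{pq})\subseteq\mathbb Q(E[p])$, so $(p-1)(q-1)\le[G:G']$. This forces $q=5$, $p=3$ and $[G:G']\geq8$. But the abelianization of a non-abelian subgroup of $\operatorname{GL}_2(\mathbb F_3)$ has order at most $4$. So $p$ is unique.

We now bound $h_p$. The group $H$ acts on $V_pE\otimes U$ through $I_{\{p\}}$. Either $\Gamma_p$ has order prime to $p$, or $\Gamma_p=\operatorname{GL}_2(\mathbb F_p)$. In the first case let $\Sigma=\Gamma_p$. In the second, let $\Sigma$ be the normalizer of a non-split Cartan subgroup. In both cases $\Sigma$ is absolutely irreducible, has order prime to $p$, and has surjective determinant. By Schur–Zassenhaus, we may lift $\Sigma$ to a subgroup of $I_{\{p\}}$.

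Let $P$ be the pro-$p$ kernel of $I_{\{p\}}\to\Gamma_p$. As $\Gamma_p$ has no quotient of order $p$, the determinant maps $P$ onto $(1+p\mathbb Z_p)/(1+p^2\mathbb Z_p)$. Fixed points lift under coprime actions, so some $\tau\in P$ commutes with $\Sigma$ and has $\det\tau\not\equiv1\pmod{p^2}$. (For related constructions of homotheties, see [14].) By Schur's lemma, $\tau$ acts on $V_pE$ as a scalar $u$ with $v(u-1)=1$, and it acts trivially on $U$. Lemma 6(1), (4) and (3) now give
$$h_p\le p^r,\qquad r=\dim(V_pE\otimes U)^\Sigma.$$
Here $r$ is the multiplicity in $U|_\Sigma$ of the dual of $V_pE|_\Sigma$. This is an absolutely irreducible two-dimensional representation whose determinant has order $p-1$. It therefore has at least $\varphi(p-1)$ Galois conjugates, and each occurs $r$ times in the rational representation $U$. Thus $2\varphi(p-1)\,r\le n$. Since $p\le3^{\varphi(p-1)}$, we get $h_p\le3^{n/2}$.

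(3) The group $G$ is abelian of exponent dividing $p-1$, and it acts faithfully and irreducibly on $U$. So $G$ is cyclic, and $U\otimes\mathbb Q_p$ is the sum of its faithful characters $\chi:G\to\mathbb Z_p^\times$, each taken once. These characters are distinct modulo $p$, and they all take the same value on complex conjugation.

The two constituents of $E[p]$ take different values on complex conjugation. By Lemma 6(5), there is therefore at most one $\chi$ with $h(H,V_pE\otimes\chi)>1$. For this $\chi$, a stable lattice has the form $T_pE_1\otimes\chi$ with $E_1$ isogenous to $E$ over $\mathbb Q$. The corresponding invariants form the subgroup of $E_1[p^\infty]$ on which Galois acts by $\chi^{-1}$. Complex conjugation is not a scalar on $E_1[p]$, so this subgroup does not contain $E_1[p]$. It is therefore cyclic, and finite by Theorem 4(2). Lemma 6(2) gives the claim.

(4) The absolute Galois group of $\mathbb Q(\sqrt\Delta)$ maps onto the subgroup of order $3$ of $\operatorname{GL}_2(\mathbb F_2)$. Its image under the determinant modulo $8$ is a $2$-group of index at most $2$ in $(\mathbb Z/8\mathbb Z)^\times$. So we can choose $\sigma\in H$ of order $3$ on $E[2]$ such that

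* $\det\sigma\equiv3\pmod4$, if $\mathbb Q(\sqrt\Delta)\ne\mathbb Q(i)$;
* $\det\sigma\equiv5\pmod8$, otherwise.

Put $e=1$ in the first case and $e=2$ in the second. The eigenvalues of $\sigma$ on $V_2E$ are $\zeta_3u$ and $\zeta_3^2\bar u$, where $u\in1+2\mathbb Z_2[\zeta_3]$ and $u\bar u=\det\sigma$. In particular, $v(1\pm u)\le e$ and $v(1\pm\bar u)\le e$.

Let $\zeta$ be an eigenvalue of $\sigma$ on $U$. At most one of $1-\zeta\zeta_3u$ and $1-\zeta\zeta_3^2\bar u$ is not a unit. That one has the form $1-\xi u$ or $1-\xi\bar u$, with $\xi$ a root of unity of $2$-power order. Its valuation is at most $e$ if $\xi=\pm1$, and at most $1/2$ otherwise. Lemma 6(3) gives $h_2\le2^{en}$.

(5) We use the identity
$$\det\Phi_4(\sigma)=(1-\det\sigma)^2+(\operatorname{tr}\sigma)^2,\tag{1.2}$$
together with the inequality $v(x^2+y^2)\le2v(x)+1$ for $x,y\in\mathbb Z_2$.

If $G\simeq\mathcal C_4$, then $n=2$. A group is not the union of two proper subgroups, so some $\sigma\in H$ generates $G$ and has $\det\sigma\equiv3\pmod4$. Then (1.1) and (1.2) give $h_2\le8$.

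For the general bound we distinguish two cases. Suppose first that a curve $E_1$ that is $\mathbb Q$-isogenous to $E$ has all its $2$-torsion rational. Let $H^2$ be the closed subgroup of $H$ generated by squares. It acts trivially on $E_1[4]$. Its image in $G$ is non-trivial, since otherwise $G$ would be an elementary abelian $2$-group and $n=1$. This image thus contains a minimal normal subgroup $N$ of $G$, which is an elementary abelian $2$-group by Proposition 7(2).

The $N$-module $U$ is a sum of $n$ lines, on each of which some element of $N$ acts as $-1$. Also, $v(\det(1+\sigma))=2$ for all $\sigma\in H^2$. Applying Lemma 6(1)–(3) to the preimage of $N$ in $H^2$ gives $h_2\le4^n$.

Suppose now that there is no such $E_1$. In a suitable basis of $T_2E$, every element of $H$ acts by a matrix $\left(\begin{smallmatrix}a&b\\2c&d\end{smallmatrix}\right)$ with $a,d$ odd. The maps $b\bmod2$ and $c\bmod2$ are homomorphisms. Both are non-trivial, for otherwise $E$ or its $2$-isogenous curve would have full rational $2$-torsion. So the elements with $b$ and $c$ odd form a non-trivial coset of a normal subgroup of index at most $4$.

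The determinant cannot be $1$ modulo $8$ on this whole coset. Otherwise the surjection $H\to(\mathbb Z/8\mathbb Z)^\times$ would factor through the quotient and have a non-trivial kernel there. Choose $\sigma$ in the coset with $\det\sigma\not\equiv1\pmod8$. Then:

* $\det(1\pm\sigma)=(1\pm a)(1\pm d)-2bc$ has valuation $1$.
* $\det\Phi_4(\sigma)$ has valuation at most $5$, by (1.2).
* For $j\ge3$, the element $\sigma^{2^{j-2}}$ has trace $\equiv2\pmod4$ and determinant $\equiv1\pmod8$. By (1.2), $\det\Phi_{2^j}(\sigma)$ has valuation $2$.
* If $m$ is not a power of $2$, then $\det\Phi_m(\sigma)$ is a unit.

In every case the valuation is at most $\frac52\varphi(m)$, and (1.1) gives $h_2\le32^{n/2}$.

(6) Here $G$ is a quotient of a subgroup of a Borel subgroup of $\operatorname{GL}_2(\mathbb F_3)$, which is isomorphic to $S_3\times\mathcal C_2$. Since $n\ge2$, the group $O_3(G)$ has order $3$. Galois acts on it by conjugation through the ratio of the two constituents of $E[3]$, that is, through the character of $\mathbb Q(\sqrt{-3})$. Hence $G\simeq S_3$ or $S_3\times\mathcal C_2$, with $n=2$ and $G'=O_3(G)$.

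A Sylow pro-$3$ subgroup of $H$ maps onto $O_3(G)$, and its determinant maps onto $1+3\mathbb Z_3$. So it contains an element $\sigma$ of order $3$ on $U$ with $\det\sigma\not\equiv1\pmod9$. Put $x=1+\operatorname{tr}\sigma$ and $y=1-\det\sigma$, so that $v(y)=1$. Then
$$\det\Phi_3(\sigma)=x^2-xy+y^2=(x-y/2)^2+3y^2/4$$
has valuation at most $3$. Hence $h_3\le27$.

Let $q\in\mathcal P$ with $q\ne3$. Since $G'$ embeds in $G/K_q$, this quotient is non-abelian. So $q$ is irreducible and $G/K_q\simeq\Gamma_q$. Thus $G$ has a cyclic quotient of order $q-1$, which forces $q=2$. Comparing the Galois action on $O_3(G)$ with its action on $A_3\subset\Gamma_2$, we find $\mathbb Q(\sqrt\Delta)=\mathbb Q(\sqrt{-3})$. Now (4) gives $h_2\le4$.

(7) We have $G/K_2\simeq\Gamma_2\simeq S_3$. By (1) and Proposition 7(2), $O_3(G)$ maps isomorphically onto $A_3$. So $O_3(G)\subseteq G'$, and the centralizer $C$ of $O_3(G)$ has index $2$ in $G$.

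Suppose that $\mathcal P$ contains a prime $p\ge5$. Then $K_p=1$ by (1), and $p$ is irreducible by (3). Hence $G\simeq\Gamma_p$ is the Galois group of $L=\mathbb Q(E[p])$, and the fixed field of $C$ is $\mathbb Q(i)$. A generator of $O_3(G)$ is a non-scalar semisimple element of $\operatorname{GL}_2(\mathbb F_p)$, so $C$ is abelian. Since $i\notin\mathbb Q(\zeta_p)$, the determinant maps $C$ onto $\mathbb F_p^\times$.

The Sylow subgroups of $C$ are normal in $G$. By Proposition 7(2) with $q=2$, the odd part of $C$ is $O_3(G)$, which has trivial determinant. Therefore the Sylow $2$-subgroup of $C$ maps onto $\mathbb F_p^\times$, and $O_2(G)$ contains an element of order $4$. By Proposition 7(2) with $q=3$, so does a quotient of $\Gamma_3$. Hence $3$ is irreducible, and $\mathbb Q(E[3])\subseteq L$ by Proposition 7(3).

It follows that $L$ contains $\mathbb Q(i,\zeta_3,\zeta_p)$, so $[G:G']\ge4(p-1)$. On the other hand, take $s\in G\setminus C$. The map $x\mapsto x^{-1}sxs^{-1}$ is a homomorphism $C\to G'$ whose kernel is the centre of $G$, which consists of scalars. So $[G:G']\le2(p-1)$, a contradiction. ∎

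We can now prove the estimate on which the non-CM case rests.

**Theorem 9.** *Let $(\mathcal P,U,H)$ be a datum, and put $h=\prod_{p\in\mathcal P}h_p$. Then:*

1. $h\le16^n$.
2. *If $2\notin\mathcal P$, then $h\le9^n$.*
3. *If $U$ is irreducible and $n\ge2$, then $h\le12^n$.*

*Proof.* We prove the three statements together by induction on $n$. The case $n=0$ is trivial, and by Lemma 6(2) we may assume that $U$ is irreducible.

Let $n=1$. If $(1,-1)\in H$, then Lemma 6(3) gives $h_2\le4$ and $h_p=1$ for odd $p$. Otherwise $H\simeq I_{\mathcal P}$ acts on $U$ through a Galois character $\chi$ with $\chi^2=1$. Any choice of stable lattices in the spaces $V_pE\otimes U$ comes from an elliptic curve that is $\mathbb Q$-isogenous to the twist $E^\chi$. So (1) and (2) follow from Theorem 4(1).

Let $n\ge2$. Removing from $\mathcal P$ the primes with $h_p=1$, we may assume that the datum is reduced. Let $h^{\rm odd}$ be the product of the $h_p$ over odd $p$. It suffices to show that $h\le12^n$ and $h^{\rm odd}\le9^n$.

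**Case 1: $G$ has a non-abelian minimal normal subgroup $N$.** Then $N\simeq S^k$ with $S$ simple. Let $r$ be the odd prime given by Theorem 5(2), let $\ell\in\{2,r\}$, and let $Q$ be a Sylow $\ell$-subgroup of $N$. The group $N$ is generated by two conjugates of $Q$. Their fixed spaces have the same dimension and meet in $U^N=0$. Hence $\dim U^Q\le n/2$.

Let $H_1\subseteq H$ be the preimage of the normalizer $N_G(Q)$. The Frattini argument gives $G=N\cdot N_G(Q)$, and $1\times N\subseteq H$ by Proposition 7(4). Therefore $H_1$ still projects onto $I_{\mathcal P}$, and $1\times Q$ is a normal subgroup of $H_1$. By Lemma 6(1) and (4),
$$h_p\le h(H_1,V_pE\otimes U^Q)\qquad\text{for all }p\in\mathcal P,\ p\ne\ell.$$
The induction hypothesis applies to the datum defined by $\mathcal P\setminus\{\ell\}$, $U^Q$ and the image of $H_1$. Taking $\ell=2$ gives $h^{\rm odd}\le9^{n/2}$. Taking $\ell=r$ gives $h_2\le16^{n/2}$ when $2\in\mathcal P$. Thus $h\le12^n$.

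In the two remaining cases all minimal normal subgroups of $G$ are abelian, and part numbers refer to Theorem 8. In the situation of part (6) we have $h\le108$ and $h^{\rm odd}\le27$, which suffices. We exclude that situation from now on.

**Case 2: $G$ is non-abelian.** By (3), every odd $p\in\mathcal P$ with $K_p=1$ is irreducible. By (1) and (2), $h^{\rm odd}\le3^n\cdot3^{n/2}<9^n$.

* If $2\notin\mathcal P$ or $h_2\le2^n$, then $h\le108^{n/2}$.
* If no odd $p\in\mathcal P$ has $K_p\ne1$, then (2), (4) and (5) give $h\le96^{n/2}$.
* Otherwise $2\in\mathcal P$, $h_2>2^n$, and $K_p\ne1$ for some odd $p\in\mathcal P$. By (1) and Proposition 7(2), $p=3$ and $2$ is irreducible. By (4), $\mathbb Q(\sqrt\Delta)=\mathbb Q(i)$. Then (7) gives $\mathcal P=\{2,3\}$, and $h\le4^n\cdot3^n$.

**Case 3: $G$ is abelian.** By Proposition 7(3), every odd prime of $\mathcal P$ is reducible. If $2\in\mathcal P$ is irreducible, then $\Gamma_2\simeq\mathcal C_3$. In that event $\Delta$ is a square and $h_2\le2^n$ by (4).

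Suppose first that $K_p\ne1$ for every odd $p\in\mathcal P$. Then $h^{\rm odd}\le3^n$ by (1). If $2\in\mathcal P$ is reducible, then Proposition 7(2) gives $\mathcal P=\{2\}$, and $h\le32^{n/2}$. Otherwise $h\le6^n$.

Suppose finally that $K_p=1$ for some $p\ge5$ in $\mathcal P$. We combine (3) with Theorem 4(2). The only other odd prime that can lie in $\mathcal P$ is $3$, and if it does, then $p\in\{5,7\}$ and $h_p\le7$. Hence
$$h^{\rm odd}\le\max(37,\ 7\cdot3^n)\le9^n.$$
This suffices if $2\notin\mathcal P$. There remain two possibilities.

* If $2\in\mathcal P$ is reducible, then $\mathcal P=\{2,5\}$, $h_5\le5$ and $G\simeq\mathcal C_4$. By (5), $h\le40$.
* If $2\in\mathcal P$ is irreducible, then $\Delta>0$. So $E$ has no cyclic isogeny of degree $15$, $21$ or $37$. Hence $3\notin\mathcal P$ and $h_p\le25$, and $h\le25\cdot2^n\le10^n$. ∎

The CM case is simpler. We reduce modulo supersingular primes, an argument that is classical for $g=1$ (see [22]).

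**Proposition 10.** *Let $A/\mathbb Q$ be geometrically isogenous to the $g$-th power of a CM elliptic curve. Then the odd part of $\#A(\mathbb Q)_{\rm tors}$ is at most $3^g$, and its $2$-part is at most $4^g$.*

*Proof.* Let $F=\mathbb Q(\sqrt D)$ be the CM field, with discriminant $D$. It is the centre of the geometric endomorphism algebra of $A$, and it acts on the tangent space by scalars. So Galois acts on this centre through the quadratic character of $F$.

Let $\ell$ be an odd prime of good reduction that is inert in $F$. Frobenius at $\ell$ anticommutes with $\sqrt D$ on the Tate module. Its characteristic polynomial is therefore $R(x^2)$, with $R\in\mathbb Z[x]$ monic of degree $g$. By Deuring's criterion the reduction is supersingular, so each root of $R$ is $\ell$ times a root of unity. Hence
$$\#A(\mathbb F_\ell)=R(1)=\prod_m\Phi_m(\ell)^{n_m},\qquad\sum_mn_m\varphi(m)=g.$$

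Put $M=\#A(\mathbb Q)_{\rm tors}$. Choose an integer $a$ that is congruent to $2$ modulo the odd part of $2DM$, and to $3$ modulo its $2$-part. The character of $F$ is odd, so one of the classes $\pm a$ consists of inert primes. By Dirichlet's theorem, we can take $\ell\equiv\varepsilon a\pmod{2DM}$ for a sign $\varepsilon$.

Now $M$ divides $\#A(\mathbb F_\ell)$. So the odd part of $M$ divides $\prod_m\Phi_m(2\varepsilon)^{n_m}$, and its $2$-part divides $\prod_m\Phi_m(3\varepsilon)^{n_m}$. These integers are non-zero, and their absolute values are at most $3^g$ and $4^g$ respectively. ∎

## 2. Proof of Theorems 1 and 2

We begin with the simple varieties.

*Proof of Theorem 2.* Let $A\in\mathcal A(g)$ be simple over $\mathbb Q$, with $g\ge2$. The geometric isogeny class of a curve with rational $j$-invariant or with CM is stable under Galois. So the geometric isotypic components of $A$ are defined over $\mathbb Q$, and $A$ is geometrically isogenous to $E^g$ for a single curve $E$. If $E$ has CM, we apply Proposition 10.

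Otherwise we may take $E$ to be defined over $\mathbb Q$. Put
$$U=\operatorname{Hom}(E_{\overline{\mathbb Q}},A_{\overline{\mathbb Q}})\otimes\mathbb Q.$$
This is a Galois representation of dimension $g$ with finite image. Evaluation gives Galois-equivariant isomorphisms $V_pE\otimes U\simeq V_pA$. A non-zero proper stable subspace of $U$ would define a non-zero proper abelian subvariety of $A$ over $\mathbb Q$, so $U$ is irreducible.

Let $\mathcal P$ be the set of primes dividing $\#A(\mathbb Q)_{\rm tors}$, and let $H$ be the image of Galois in $I_{\mathcal P}\times\operatorname{GL}(U)$. Since $A(\mathbb Q)[p^\infty]=(V_pA/T_pA)^H$, Theorem 9(3) gives $\#A(\mathbb Q)_{\rm tors}\le12^g$. ∎

By Theorem 9(2) and Proposition 10, the same argument bounds the odd part by $9^g$.

*Proof of Theorem 1.* Let $A\in\mathcal A(g)$. Choose abelian subvarieties $0=A_0\subset\dots\subset A_s=A$ over $\mathbb Q$ such that each quotient $B_i=A_i/A_{i-1}$ is simple over $\mathbb Q$. Then $B_i\in\mathcal A(g_i)$ with $\sum g_i=g$. By left exactness,
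$$\#A(\mathbb Q)_{\rm tors}\quad\text{divides}\quad\prod_{i=1}^s\#B_i(\mathbb Q)_{\rm tors}.\tag{2.1}$$
If $g_i=1$, the $i$-th factor is at most $16$ and its odd part is at most $9$, by Theorem 4(1). If $g_i\ge2$, these bounds are $12^{g_i}$ and $9^{g_i}$, as we have just shown. Hence $B(g)\le16^g$ and $B^{\rm odd}(g)\le9^g$. Example 3.1 shows that both are equalities.

If $\#A(\mathbb Q)_{\rm tors}=16^g$, then every $B_i$ is an elliptic curve with $16$ rational torsion points. Its torsion subgroup is then $\mathcal C_2\times\mathcal C_8$, and $A$ is isogenous over $\mathbb Q$ to $\prod_iB_i$. ∎

*Proof of Corollary 3.* By Theorem 1, it suffices to show that if $E$ has no CM, then it is isogenous to a curve over $\mathbb Q$. This is known (compare Fité and Guitart [6]), and we recall the argument.

The curve $E$ is isogenous to all its conjugates. Choose isogenies $\mu_\sigma:{}^\sigma E\to E$, and consider the cocycle
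$$c(\sigma,\tau)=\mu_\sigma\,{}^\sigma\!\mu_\tau\,\mu_{\sigma\tau}^{-1}\in\mathbb Q^\times.$$
Taking degrees shows that $c^2$ is a coboundary. The maps $f\mapsto{}^\sigma\!f\circ\mu_\sigma^{-1}$ define a projective representation with cocycle $c^{-1}$ on the $g$-dimensional space $\operatorname{Hom}(E,A_{\overline{\mathbb Q}})\otimes\mathbb Q$. Taking determinants shows that $c^g$ is a coboundary.

As $g$ is odd, $c$ is itself a coboundary. We may therefore rescale the $\mu_\sigma$ by rational numbers so that $\mu_\sigma\,{}^\sigma\!\mu_\tau=\mu_{\sigma\tau}$. By Ribet [23, Theorem 8.2], such a system descends $E$ to $\mathbb Q$ up to isogeny. ∎

## 3. Examples

The first example shows that Theorem 1 is sharp. The other two show that the torsion in $\mathcal A(g)$ is not limited to the primes in Mazur's list.

**Example 3.1.** By Theorem 4(1), there are elliptic curves $E_1$ and $E_2$ over $\mathbb Q$ with torsion subgroups $\mathcal C_2\times\mathcal C_8$ and $\mathcal C_9$. The varieties $E_1^g$ and $E_2^g$ lie in $\mathcal A(g)$, and they have $16^g$ and $9^g$ rational torsion points respectively.

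**Example 3.2.** Let $E/\mathbb Q$ be an elliptic curve, let $p$ be a prime, and put $K=\mathbb Q(E[p])$. The variety $\operatorname{Res}_{K/\mathbb Q}E_K$ is geometrically a power of $E$, and it has a rational point of order $p$. By (2.1), so does one of its $\mathbb Q$-simple subquotients. For $p\ge11$ this subquotient is not an elliptic curve. Thus every prime $p\geq 11$ divides the torsion order of some variety covered by Theorem 2.

**Example 3.3.** An elliptic curve $E/\mathbb Q$ with $j(E)=-7\cdot11^3$ has a rational $37$-isogeny, and the points of its kernel are defined over a cyclic field $K$ of degree dividing $36$. The $\mathbb Q$-simple subquotients of $\operatorname{Res}_{K/\mathbb Q}E_K$ correspond to the representations $U=\mathbb Q(\zeta_m)$, where $m$ divides $[K:\mathbb Q]$. By (2.1), one of them has a rational point of order $37$. This is the situation of Theorem 8(3), which shows that the $37$-primary torsion of that variety has order exactly $37$.
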